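\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\def\bfk{\mathbf{k}}
\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\bbA{\mathbb{A}}
\def\bbP{\mathbb{P}}
\def\Ga{\mathbb{G}_a}
\def\sO{\mathcal{O}}
\def\sT{\mathcal{T}}
\def\sN{\mathcal{N}}
\def\sQ{\mathcal{Q}}
\def\sE{\mathcal{E}}
\def\g{\mathfrak{g}}
\def\Aut{\mathsf{Aut}}
\def\Bir{\mathsf{Bir}}
\def\GL{\mathsf{GL}}
\def\Tr{\mathsf{Tr}}
\def\sfB{\mathsf{B}}
\def\sfE{\mathsf{E}}
\def\sfT{\mathsf{T}}
\def\sfU{\mathsf{U}}
\def\id{\mathsf{id}}
\def\Xb{\overline{X}}
\def\Yb{\overline{Y}}
\DeclareMathOperator{\Spec}{Spec}
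\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Der}{Der}
\numberwithin{equation}{section}

\begin{document}

\title[The automorphism group of the affine space]{Varieties with the same automorphism group as the affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any field of characteristic zero and for $n\geq 2$, we determine all normal, geometrically connected varieties whose automorphism group is abstractly isomorphic to that of $\bbA^n$. They are the products $\bbA^n\times Z$, where $Z$ has no non-constant regular function and no non-trivial automorphism. Among geometrically connected quasi-affine varieties, we show that $\bbA^n$ is determined by its automorphism group for every $n\geq 1$, over all fields of characteristic zero and all algebraically closed fields other than $\overline{\F}_p$.
\end{abstract}

\maketitle

\section{Introduction}

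\subsection{Characterization of the affine space}
A \textbf{variety} over a field $\bfk$ is a reduced, separated scheme of finite type. We write $\Aut(X)$ for the group of $\bfk$-automorphisms of $X$, with no extra structure, and $\sO(X)$ for its algebra of regular functions.

\begin{thmA}
Let $\bfk$ be a field of characteristic $0$, let $n\geq 2$, and let $X$ be a normal, geometrically connected variety over $\bfk$. The groups $\Aut(X)$ and $\Aut(\bbA^n_\bfk)$ are isomorphic if and only if
\[
X\simeq \bbA^n_\bfk\times Z\quad\text{for a variety $Z$ with $\sO(Z)=\bfk$ and $\Aut(Z)=\{\id\}$.}
\]
\end{thmA}

Here $X$ may have any dimension and need not be affine, or even quasi-projective. The field may be countable. Three examples, constructed in Section~\ref{sec:examples}, show that the other hypotheses are needed.

\smallskip
$\bullet$ The theorem fails for $n=1$: some smooth projective surface has the same automorphism group as $\bbA^1$.

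\smallskip
$\bullet$ It fails in every positive characteristic, even when $X$ is smooth.

\smallskip
$\bullet$ It fails without normality: there is an irreducible complex variety $X$ with $\Aut(X)\simeq\Aut(\bbA^n_\C)$ and $\sO(X)=\C$.

\smallskip
None of these phenomena occurs for quasi-affine varieties over the following fields.

\begin{thmB}
Let $\bfk$ be a field of characteristic $0$, or an algebraically closed field which is not the algebraic closure of a finite field. Let $n\geq 1$, and let $X$ be a geometrically connected quasi-affine variety over $\bfk$. If $\Aut(X)\simeq\Aut(\bbA^n_\bfk)$, then $X\simeq\bbA^n_\bfk$.
\end{thmB}

We do not treat $\bfk=\overline{\F}_p$, because our argument needs a homothety of infinite order.

\subsection{Previous results}
Cantat, Regeta and Xie \cite{CRX} proved Theorem~B for $X$ affine and $\bfk$ uncountable and algebraically closed, and asked for weaker hypotheses on $\bfk$. They also observed that the products $\bbA^n\times Z$, with $Z$ projective and $\Aut(Z)$ trivial, prevent an extension to quasi-projective varieties. Theorem~A says that products of this kind are the only obstruction among normal varieties.

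Before that, D\'eserti \cite{Des} studied the complex plane and Kraft \cite{Kr17} treated isomorphisms of ind-groups. Kraft, Regeta and van Santen \cite{KRS} considered irreducible quasi-projective complex varieties of dimension $n$ which are either quasi-affine and toric, or smooth with finite Picard group and non-zero Euler characteristic. The main tool of \cite{CRX}, a theorem on algebraic families of commuting automorphisms, is extended to solvable families and quasi-affine varieties in \cite{CKRS}. A birational analogue of the problem is studied in \cite{RUS}.

\subsection{Actions of the elementary group}
In \cite{CRX}, uncountability provides algebraic families in $\Aut(X)$. We extract them from countable subgroups instead. For a polynomial $P$ that does not involve $x_i$, let $e_i(P)$ be the automorphism of $\bbA^n$ which adds $P$ to the $i$-th coordinate. For $n\geq 2$, the \textbf{elementary group} $\sfE_n$ is generated by the $e_i(P)$ with rational coefficients. Our method also describes the varieties on which this group acts faithfully.

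\begin{thmC}
Let $X$ be a geometrically irreducible variety over a field $\bfk$ of characteristic $0$. Assume that $X$ is affine and $n\geq 2$, or that $X$ is normal and $n\geq 3$. The following are equivalent:
\begin{enumerate}
\item $\Aut(\bbA^n_\bfk)$ embeds in $\Aut(X)$ as an abstract group;
\item $\sfE_n$ embeds in $\Aut(X)$;
\item $X\simeq \bbA^n_\bfk\times Z$ for some variety $Z$.
\end{enumerate}
\end{thmC}

We do not know whether this holds for $n=2$ and all normal varieties.

The starting point is Lemma~\ref{lem:cara}: in dimension $d$, any finite set of birational maps is dominated, as far as degrees are concerned, by $d$ of its elements. This implies that many translations act on $X$ with small degree (Section~\ref{sec:deg}). From there we obtain actions of the additive group, in characteristic $0$ (Section~\ref{sec:zero}) and in characteristic $p$ (Section~\ref{sec:p}). For Theorem~A we must also show that $X$ has a non-constant regular function; this is done in Section~\ref{sec:functions}.

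\section{Degrees}\label{sec:deg}

In this section $\bfk$ is algebraically closed, of any characteristic. Let $\Xb$ be an irreducible normal projective variety of dimension $d\geq 1$, with a very ample effective divisor $H$.

\subsection{Degrees and Siu's inequality}
For $g\in\Bir(\Xb)$, let $H_g$ be the pull-back of $H$ to a model on which $g$ is a morphism. It is a nef divisor. Computing intersections on a common model, we set $\deg(g)=H_g\cdot H^{d-1}$; then
\[
\deg(gh)=H_g\cdot (H_{h^{-1}})^{d-1}.
\]
Siu's inequality states that if $P$ and $Q$ are nef and $P^d>0$, then
\[
d\,\frac{Q\cdot P^{d-1}}{P^d}\,P-Q
\]
is pseudo-effective; see \cite[Theorem 2.2.15]{Laz}, and \cite{Cut} for arbitrary fields. As in \cite{Dang}, the choice $P=H$, $Q=H_g$ gives $\deg(gh)\leq d\deg(g)\deg(h)$. So $\ell(g):=\log(d\deg(g))$ is non-negative and subadditive, and we may define
\[
\|g\|=\lim_{m\to+\infty}\ell(g^m)/m .
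\]

Let $U\subset\Xb$ be a dense open subset, and let $D$ be the sum of the prime divisors contained in $\Xb\setminus U$. A function $f\in\sO(U)$ is a quotient of two sections of $c_fH$, for some integer $c_f$. For $g\in\Aut(U)$, the polar divisor of $g^*f=f\circ g$ therefore has degree at most $c_f\deg(g)$. Hence
\begin{equation}\label{eq:poles}
g^*f\in H^0(\Xb,c_f\deg(g)D).
\end{equation}
Recall also that $\dim H^0(\Xb,mD)=O(m^d)$.

\begin{lem}\label{lem:cara}
Every non-empty finite set $S\subset\Bir(\Xb)$ contains elements $g_1,\dots,g_d$, not necessarily distinct, such that
\[
\deg(gh)\leq d^{d+1}\max_i\deg(g_ih)\qquad(\forall g\in S,\ \forall h\in\Bir(\Xb)).
\]
\end{lem}

\begin{proof}
Choose the $g_i$ in $S$ so that $\mu=H_{g_1}\cdots H_{g_d}$ is maximal; then $\mu\geq H^d>0$. Set $P=\sum_iH_{g_i}$. We have $P^d\geq\mu$, and $H_g\cdot P^{d-1}\leq d^{d-1}\mu$ for $g\in S$. By Siu's inequality, $d^dP-H_g$ is pseudo-effective. Intersect this class with $(H_{h^{-1}})^{d-1}$.
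\end{proof}

\subsection{Commuting transformations}
The next lemma is a birational counterpart of the rank bound of Dinh and Sibony \cite{DS}. When a group is mapped to $\Bir(\Xb)$, we apply $\ell$ and $\|\cdot\|$ directly to its elements.

\begin{lem}\label{lem:rank}
For every homomorphism $\Z^{d+1}\to\Bir(\Xb)$ and every $\varepsilon>0$, there is a non-zero $g\in\Z^{d+1}$ with $\|g\|+\|-g\|<\varepsilon$.
\end{lem}

\begin{proof}
The function $\|\cdot\|$ is subadditive and positively homogeneous on $\Z^{d+1}$. It extends to a convex, positively homogeneous function on $\R^{d+1}$.

Let $S\subset\Z^{d+1}$ be finite and non-empty. Apply Lemma~\ref{lem:cara} to the sets $m!\,S$ and extract a subsequence. We get $S'\subset S$, with at most $d$ elements, such that
\[
\|g+h\|\leq\max_{g'\in S'}\|g'+h\|
\]
for all $g\in S$ and all rational $h$, hence for all real $h$. Suppose that $\|\cdot\|$ is differentiable at $h$, with differential $\chi_h$. Replace $h$ by $mh$, subtract $m\|h\|$ and let $m\to+\infty$; this gives $\chi_h(g)\leq\max_{S'}\chi_h$.

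Assume that $d+1$ of these differentials, $\chi_0,\dots,\chi_d$, are linearly independent. Choose $S=\{g_0,\dots,g_d\}$ with $\chi_j(g_j)>0>\chi_j(g_i)$ for $i\neq j$. Some $g_j$ is not in $S'$, which is a contradiction. So all the $\chi_h$ vanish on a common line $L$. For $g\in L$ we have
\[
\|h\|=\chi_h(h)=\chi_h(h-g)\leq\|h-g\|.
\]
Points of differentiability are dense, so $\|g\|=0$. Finally, by Dirichlet's theorem, there are non-zero lattice points arbitrarily close to $L$.
\end{proof}

\subsection{Degrees of translations}
In the following lemma, $A_N$ plays the role of the set of numbers with $N$ digits in base $t$. The bound does not depend on how many different digits there are.

\begin{lem}\label{lem:digits}
Let $t$ be an automorphism of an abelian group $A$, and let $A\rtimes\langle t\rangle\to\Bir(\Xb)$ be a homomorphism. Let $(A_N)_{N\geq 1}$ be finite symmetric subsets of $A$ containing $0$ such that
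\[
A_N+A_N\subset A_{N+1},\qquad tA_N\subset A_{N+1},\qquad A_{N+M}\subset A_N+t^NA_M.
\]
Set $\phi(N)=\max_{A_N}\ell$ and $\kappa=\|t\|+\|t^{-1}\|$. Then $\limsup\phi(N)/N\leq d^2\kappa$.
\end{lem}

\begin{proof}
The function $\phi$ is non-decreasing. The inclusion $A_{N+1}\subset A_1+tA_N$ shows that $\phi(N+1)-\phi(N)$ is bounded, so $\rho=\limsup\phi(N)/N$ is finite.

Apply Lemma~\ref{lem:cara} to $S=A_{dN+d+1}$, and call $g_0,\dots,g_{d-1}$ the resulting elements. Write
\[
g_i=\sum_{j=0}^{d-1}t^{jN}a_{ij}+t^{dN}b_i,\qquad a_{ij}\in A_N,\quad b_i\in A_{d+1},
\]
and set $v=\sum_{j}t^{jN}a_{jj}$. Then $v\in A_{dN+d}$, so $A_{dN+d}\subset S-v$. In $g_i-v$ the term of index $j=i$ disappears. Each of the other $d-1$ terms is conjugate by $t^{jN}$ to an element of $A_{N+1}$. Since $1+2+\dots+d\leq d^2$, we obtain
\[
\phi(dN+d)\leq\max_i\ell(g_i-v)+O(1)\leq(d-1)\phi(N+1)+d^2\kappa N+o(N).
\]
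Thus $d\rho\leq(d-1)\rho+d^2\kappa$.
\end{proof}

For $j\geq 1$, let $\sfB_j$ be the group of maps $x\mapsto\lambda^jx+r$ with $\lambda\in\Q_{>0}$ and $r\in\Q$. Let $u_r$ be the translation by $r$.

\begin{pro}\label{pro:small}
Let $\sfB_j\to\Bir(\Xb)$ be a homomorphism and let $\varepsilon>0$. There are arbitrarily large integers $M$ for which one can find an integer $e\geq 1$ such that $\deg(u_{m/e})\leq M^\varepsilon$ for $m=0,\dots,M$.
\end{pro}

\begin{proof}
By Lemma~\ref{lem:rank}, $\sfB_j$ contains a homothety $t$ of ratio $a/b>1$, with $a,b$ coprime positive integers, such that $d^2(\|t\|+\|t^{-1}\|)<\varepsilon\log a$. This inequality passes to the powers of $t$, so we may assume $a\geq 2b$. Set
\[
A_N=\{m/b^N\;;\;m\in\Z,\ |m|\leq a^N\}\subset\Q.
\]
The first two inclusions of Lemma~\ref{lem:digits} are clear. For the third, let $0\leq m\leq a^{N+N'}$ and write $m=m_1b^{N'}+m_2a^N$ with $0\leq m_1<a^N$. Then $|m_2|\leq a^{N'}$, as required. Lemma~\ref{lem:digits} gives the result, with $M=a^N$ and $e=b^N$ for large $N$.
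\end{proof}

\section{Actions of additive groups in characteristic zero}\label{sec:zero}

In this section $\bfk$ has characteristic $0$.

\subsection{Unipotent automorphisms}
We call $u\in\Aut(X)$ \textbf{unipotent} if it is the time-one map of an algebraic action of $\Ga$. Since $\Z$ is dense in $\Ga$, this action is unique, and it commutes with every automorphism that commutes with $u$. We denote its vector field by $\log u$. A product of commuting unipotent automorphisms is unipotent, and their logarithms add up.

\begin{pro}\label{pro:unip}
Let $\sfB_j\to\Aut(X)$ be a homomorphism, and let $u$ be the image of $u_1$. Then $u$ is unipotent in each of the following cases:
\begin{enumerate}
\item[(a)] $X$ is quasi-affine;
\item[(b)] $X$ is normal and geometrically irreducible, and the image of $\sfB_j$ lies in a perfect group $G\subset\Aut(X)$ with no proper subgroup of finite index.
\end{enumerate}
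\end{pro}

The dimension count in Steps 2 and 3 below is in the spirit of \cite{Ur}. For affine varieties, Step 4 is a case of a theorem of Kraft \cite{Kr18}.

\begin{proof}
By uniqueness and Galois descent, we may assume that $\bfk$ is algebraically closed.

\smallskip
\noindent\textit{Step 1. Eigenvalues.} Let $\sfB_j$ act on a function field $K$ over $\bfk$. Suppose that a finite dimensional subspace $W\subset K$, whose ratios generate $K$, is stable under $\hat u=h\cdot u^*$ for some $h\in K^*$. We claim that $\hat u$ has only one eigenvalue on $W$.

Let $\Lambda\subset\bfk^*$ be the group of eigenvalues of $u^*$ on $K$. It contains the ratios of the eigenvalues of $\hat u$ on $W$, and it is generated by them. Indeed, let $f\in K$ be an eigenvector, and let $W^m$ be the span of the products of $m$ elements of $W$. For large $m$, the space $\{w\in W^m\,;\,fw\in W^m\}$ is non-zero and stable under $h^mu^*$. So $f$ is a ratio of two eigenvectors of $h^mu^*$ in $W^m$.

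For every $m\geq 1$, $u$ is conjugate to $u^{m^j}$. An eigenvector of $(u^*)^{m^j}$ generates a finite dimensional $u^*$-stable space, so its eigenvalue has an $m^j$-th root in $\Lambda$. Thus $\Lambda$ is divisible and finitely generated, hence trivial. This proves the claim.

\smallskip
\noindent\textit{Step 2. Case (a).} Replacing $j$ by a multiple, we may assume that $\sfB_j$ preserves every component $U$ of the smooth locus of $X$. Suppose $d=\dim U\geq 1$ and let $f\in\sO(U)$. Apply Proposition~\ref{pro:small} with $\varepsilon<1/d$. By \eqref{eq:poles}, the $M+1$ functions $u_{m/e}^*f$ lie in a space of dimension $O(M^{\varepsilon d})$, so they are linearly dependent for large $M$. Hence $f$ lies in a finite dimensional space which is stable under $u_{1/e}^*$, and therefore under $u^*$.

Step~1, applied with $h=1$ and $1\in W$, shows that $u^*-1$ is locally nilpotent on each $\sO(U)$, hence on $\sO(X)$. So $\log u^*$ is a locally nilpotent derivation. It defines a $\Ga$-action on $\Spec R$ for some finitely generated subalgebra $R\subset\sO(X)$ such that $X$ is open in $\Spec R$. The complement of $X$ is stable under $\Z$, hence under $\Ga$.

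\smallskip
\noindent\textit{Step 3. Case (b): a rational flow.} Set $K=\bfk(X)$. We show:
\begin{itemize}
\item[$(*)$] for each $f\in K$ there is $F\in K(T)$ such that $(u^m)^*f=F(m)$ for all but finitely many $m\in\Z$.
\end{itemize}
The field $C=K^G$ is algebraically closed in $K$, because $G$ has no non-trivial finite quotient. The rational map from $X$ to a projective model of $C$ has a $G$-stable domain of definition. Its geometric generic fiber is a normal irreducible variety over $\overline C$ on which $G$ acts, with function field $K\otimes_C\overline C$. Since $F$ is unique, $(*)$ descends from this field to $K$. So we may assume $K^G=\bfk$ and $d=\dim X\geq1$.

Let $\Xb$ be a smooth projective model of $K$ on which all prime divisors of $X$ appear, and let $D_1,\dots,D_s$ be its other prime divisors. Any homomorphism from $G$ to a residually finite group or to an abelian group is trivial. Hence $G$ acts trivially on the finitely generated group $\sO(X)^*/\bfk^*$, and then on $\sO(X)^*$. Likewise $G$ acts on the Albanese variety of $\Xb$ by translations, and then trivially. As $K^G=\bfk$, we get $\sO(X)^*=\bfk^*$ and $\Pic^0(\Xb)=0$. It follows that $\Pic(\Xb)$ is finitely generated, that the $D_i$ are numerically independent, and that $G$ acts trivially on the class group $\Pic(\Xb)/\langle D_1,\dots,D_s\rangle$ of $X$.

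For $g\in G$, let $g^*H$ be the push-forward of $H_g$ to $\Xb$. There are integers $n_i(g)$ and a function $h_g$, unique up to a scalar, such that
\[
g^*H=H+\sum_in_i(g)D_i+\mathrm{div}(h_g).
\]
Pseudo-effective classes of degree at most $1$ form a compact set, so $|n_i(g)|\leq c\deg(g)$ for a constant $c$. The operators $\hat g=h_g\cdot g^*$ satisfy $\widehat{g^m}=\hat g^{\,m}$ up to scalars, and
\[
\hat g\,\big(H^0(\Xb,H)\big)\subset H^0\Big(\Xb,H+\sum_in_i(g)D_i\Big).
\]
The dimension count of Step~2 now shows that $H^0(\Xb,H)$ lies in a finite dimensional $\hat u$-stable space $W$. By Step~1 we may scale $\hat u$ so that it is unipotent on $W$. Then $\hat u^m(w)$ is a polynomial in $m$ for every $w\in W$, and $(*)$ follows by taking ratios.

\smallskip
\noindent\textit{Step 4. Case (b): regularity.} Return to the original $X$. The homomorphism $f\mapsto F$ defines a rational map $\Phi\colon\bbA^1\times X\dashrightarrow X$ with $\Phi(m,\cdot)=u^m$ for almost all $m\in\Z$. Let $\Gamma\subset\bbA^1\times X\times X$ be the closure of its graph. The generic fiber of $\Gamma\to\bbA^1$ is geometrically integral. So, for almost all $m\in\Z$, the fiber $\Gamma_m$ is integral of dimension $\dim X$, and equals the graph of $u^m$.

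The set of points of $\bbA^1$ over which $\Gamma\to\bbA^1\times X$ is an isomorphism is constructible \cite[9.6.1]{EGA}. It is infinite, so it contains the generic point. Hence $\Phi$ is a morphism over a dense open subset of $\bbA^1$. The identity $\Phi(T+m,x)=u^m(\Phi(T,x))$ shows that $\Phi$ is a morphism everywhere. It is an action because $\Z$ is dense in $\Ga$.
\end{proof}

\subsection{The vector fields of the elementary group}\label{par:fields}
Let $n\geq 2$ and let $\varphi\colon\sfE_n\to\Aut(X)$ be injective, with $X$ geometrically irreducible, and affine or normal. The group $\sfE_n$ is generated by divisible subgroups, so it has no proper subgroup of finite index. It is perfect, since $e_i(P)$ is the commutator of a translation and some $e_i(Q)$.

Let $P$ be a monomial. The maps which multiply $x_i$ by $\lambda$ and another coordinate by $\lambda^{-1}$ belong to $\sfE_n$. They conjugate $e_i(rP)$ to $e_i(\lambda^jrP)$ for some $j\geq 1$. By Proposition~\ref{pro:unip}, $\varphi(e_i(P))$ is unipotent. We can therefore define
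\[
\theta_i(P)=\log\varphi(e_i(P)),\qquad \partial_i=\theta_i(1)\neq 0,
\]
for every $P$ with integer coefficients not involving $x_i$. Each $\theta_i$ is additive, and its values commute.

Let $i\neq j$, and suppose that $P$ involves neither $x_i$ nor $x_j$. Conjugating $e_j(Q)$ by $e_i(mP)$ substitutes $x_i+mP$ for $x_i$ in $Q$. The resulting identity between vector fields is algebraic in $m$, and its derivative at $m=0$ is
\begin{equation}\label{eq:bracket}
[\theta_i(P),\theta_j(Q)]=\theta_j\left(P\,\partial Q/\partial x_i\right).
\end{equation}

\subsection{Proof of Theorem C}
Only $(2)\Rightarrow(3)$ needs a proof. Set $R=\sO(X)$; the $\partial_i$ are commuting locally nilpotent derivations of $R$. We first find $t\in R$ with $\partial_1t=1$.

\smallskip
\noindent\textit{The affine case.} Suppose that $\partial_2R$ is contained in a maximal ideal $\mathfrak m$. Then $\mathrm{ad}\,\partial_2$ acts on the finite dimensional spaces $\Der(R)/\mathfrak m^N\Der(R)$. By \eqref{eq:bracket}, it is both nilpotent and surjective on the span of the images of the $\theta_1(x_2^j)$, $j\geq 0$. So these images vanish for all $N$. By Krull's theorem $\partial_1=0$, a contradiction.

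Thus $1=\sum_lg_l\,\partial_2f_l$ for some $z=\sum_lg_l\otimes f_l\in R\otimes_\bfk R$. Define
\[
\beta_j(g\otimes f)=\frac{g\;\theta_2(x_1^j)(f)}{j!},\qquad\delta=\partial_1\otimes1+1\otimes\partial_1.
\]
By \eqref{eq:bracket}, $\partial_1\beta_{j+1}=\beta_j+\beta_{j+1}\delta$. The finite sum $t=\sum_{j\geq0}(-1)^j\beta_{j+1}(\delta^jz)$ therefore satisfies $\partial_1t=\beta_0(z)=1$.

\smallskip
\noindent\textit{The normal case.} Here $n\geq 3$. Set $K=\bfk(X)$ and $\xi_j=\theta_3(x_1^j)$. By \eqref{eq:bracket}, $\xi_{i+j}=[\theta_2(x_1^i),\theta_3(x_1^jx_2)]$. Since $\Der(K)$ has dimension $\dim X$ over $K$, the matrix $(\xi_{i+j}f)_{i,j}$ has rank at most $2\dim X$ for each $f\in K$. Letting $f$ run over a transcendence basis, we see that the ideal
\[
I=\Big\{\sum_i a_iT^i\in K[T]\;;\;\sum_i a_i\xi_{i+j}=0\text{ for all }j\geq0\Big\}
\]
is non-zero. It is proper because $\xi_0\neq0$. Let $\chi=T^m+a_{m-1}T^{m-1}+\cdots$ be its monic generator.

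We argue as in Fatou's lemma on recurrent sequences. Let $O$ be the local ring of a prime divisor of $X$. The map $T^i\mapsto(\xi_i,\dots,\xi_{i+m-1})$ embeds the image of $O[T]$ in $K[T]/I$ into the finite $O$-module $\Der(O)^m$. So the roots of $\chi$ are integral over $O$, and $\chi\in O[T]$. By normality, $\chi\in R[T]$.

Taking the bracket of $\partial_1$ with the relations $\sum_i a_i\xi_{i+j}=0$ gives $\partial_1\chi+d\chi/dT\in I$. This polynomial has degree less than $m$, so it vanishes. Thus $t=-a_{m-1}/m$ satisfies $\partial_1t=1$.

\smallskip
\noindent\textit{Conclusion.} We show by induction on $m\leq n$ that there is a morphism $X\to\bbA^m$ which is equivariant for the action of $\Ga^m$ generated by $\partial_1,\dots,\partial_m$. For $m=1$, take $t$. Given such a morphism $(t_1,\dots,t_{m-1})$, set
\[
s=\sum_{j\geq0}\frac{(-1)^j}{(j+1)!}\,\theta_1(x_m^{j+1})\big(\partial_m^jt_1\big).
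\]
By \eqref{eq:bracket}, $\partial_ms=\partial_1t_1=1$, and $\partial_is=0$ for $i<m$. The flow of $\partial_m$ identifies $X$ with $s^{-1}(0)\times\bbA^1$, and $s^{-1}(0)$ is stable under $\Ga^{m-1}$. This completes the induction. For $m=n$ we get $X\simeq\bbA^n\times Z$, where $Z$ is the fiber over $0$. \qed

\section{Vector fields and regular functions}\label{sec:functions}

\begin{pro}\label{pro:functions}
Let $X$ be a normal, geometrically irreducible variety in characteristic $0$. Suppose that $X$ carries regular vector fields $V_j$ and $W_j$, $j\geq0$, such that $V_0\neq0$ and
\[
[W_0,V_j]=jV_{j-1},\qquad[V_0,W_j]=jW_{j-1}\qquad(\forall j\geq0).
\]
Then $\sO(X)\neq\bfk$.
\end{pro}

\subsection{Slopes}
We use the following results of \cite[\S\S 2 and 4]{GKP}. Let $\Yb$ be a smooth complex projective variety. Let $\alpha$ be a non-zero linear form on $N^1(\Yb)_\R$ which is non-negative on effective divisors. Define the slope of a torsion-free sheaf to be $\alpha(c_1)/\mathrm{rank}$. Then Harder--Narasimhan filtrations exist, and reflexive tensor products of semistable sheaves are semistable. In particular, if $\mu$ is the smallest slope in the filtration of $\sT$, all non-zero subsheaves of $(\sT^{\otimes m})^\vee$ have slope at most $-m\mu$. The use of these filtrations to study foliations is borrowed from Campana and P\u{a}un \cite{CP}.

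\subsection{Proof of Proposition~\ref{pro:functions}}
The data are defined over a countable field, and $\sO(X)$ commutes with field extensions, so we may assume $\bfk=\C$. Let $\g$ be the Lie algebra generated by the $V_j$ and $W_j$. Then $\g=[\g,\g]$, and
\begin{itemize}
\item[(P)] every homomorphism from $\g$ to a Lie algebra which is finite dimensional over some extension of $\C$ vanishes.
\end{itemize}
Indeed, $\mathrm{ad}\,W_0$ is nilpotent and surjective on the span of the images of the $V_j$. The same argument applies to the $W_j$.

\smallskip
\noindent\textit{Step 1. A minimal quotient.} Among the $\g$-stable fields $\C\subset K\subset\C(X)$ that are not killed by $\g$, choose one of minimal transcendence degree. By flattening \cite{RG} and resolution of singularities, $K$ has a smooth projective model $\Yb$ such that every prime divisor of $X$ dominates either $\Yb$ or a prime divisor of $\Yb$. Let $D$ be the sum of the finitely many prime divisors of $\Yb$ that are not dominated by a prime divisor of $X$. Set $Y=\Yb\setminus D$.

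The local ring of a prime divisor of $Y$ is the intersection of $K$ with the local ring of a prime divisor of $X$. Hence $\g$ acts on $Y$ by regular vector fields. Moreover $\sO(Y)\subset\sO(X)$, by normality. So it suffices to prove that $D$ is big.

Assume that it is not. Then $D$ lies on the boundary of the pseudo-effective cone, and there is a form $\alpha$ as above with $\alpha(D)=0$. This form is positive on big divisors. A homomorphism over $Y$ between torsion-free sheaves on $\Yb$ extends to $\Yb$ after a twist by a multiple of $D$, and this twist does not change slopes.

\smallskip
\noindent\textit{Step 2. Positivity.} Let $\sT$ be the saturated subsheaf of $T_{\Yb}$ whose generic fiber is the span $K\g\subset\Der(K)$. Let $\sQ=\sT/\sN$ be the last quotient of its Harder--Narasimhan filtration, and let $\mu$ be the slope of $\sQ$. We claim that $\mu>0$.

For $V\in\g$, the bracket with $V$ induces an $\sO_Y$-linear map $\sN|_Y\to\sQ|_Y$. It is zero, by comparison of slopes. So $\g$ acts on the generic fiber $Q$ of $\sQ$, and this action obeys the Leibniz rule. Choose a $K$-basis $(q_i)$ of $Q$ in the image of $\g$. Let $K'\subset K$ be the field generated by the coordinates of all elements of this image. By the Leibniz rule, $K'$ and $\bigoplus_i K'q_i$ are $\g$-stable.

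If $\g$ killed $K'$, then $\bigoplus_i K'q_i$ would be a finite dimensional $K'$-linear representation of $\g$, trivial by (P). The image of $\g=[\g,\g]$ in $Q$ would then be zero, which is absurd. By minimality, $K$ is therefore algebraic over $K'$. By Cramer's rule, $K'$ is generated by ratios of sections of $\det\sQ$ over $Y$. So $\det\sQ+mD$ is big for large $m$, and $\mu>0$.

\smallskip
\noindent\textit{Step 3. A Wronskian estimate.} Let $C\subset K$ be the subfield killed by $\g$, and let $B$ be a divisor on $\Yb$. We claim that $H^0(Y,B)\subset K$ spans a finite dimensional space over $C$.

Let $s_1,\dots,s_N\in H^0(Y,B)$ be linearly independent over $C$. For $m\geq0$, let $E_m\subset K^N$ be the space of vectors $(a_i)$ such that
\[
\sum_ia_i\,\xi_1\cdots\xi_j(s_i)=0\qquad\text{for all $0\leq j<m$ and $\xi_1,\dots,\xi_j\in K\g$.}
\]
The intersection of the $E_m$ is stable under the action of $\g$ on coordinates. If it were non-zero, a non-zero vector of minimal support, scaled so that one coordinate equals $1$, would lie in $C^N$. This contradicts the independence of the $s_i$. So $E_m=0$ for large $m$.

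Let $\sE_m\subset\sO_{\Yb}^N$ be the saturated subsheaf with generic fiber $E_m$. For $(a_i)\in E_m$, the expression $\sum_ia_i\,\xi_1\cdots\xi_m(s_i)$ is $K$-linear in each $\xi_l$. It is multiplied by $f$ when all the $s_i$ are multiplied by $f\in K$. Taking for $f$ a local equation of $B$, we see that it defines an injection over $Y$,
\[
\sE_m/\sE_{m+1}\hookrightarrow(\sT^{\otimes m})^\vee\otimes\sO(B).
\]
Let $r_m\leq(\dim Y)^m$ be the rank of $\sE_m/\sE_{m+1}$. Adding first Chern classes, we get
\[
0\leq\sum_mr_m\,(\alpha(B)-m\mu).
\]
Fix $m_0$ with $m_0\mu\geq|\alpha(B)|+1$. Then $\sum_{m\geq m_0}r_m\leq|\alpha(B)|\sum_{m<m_0}r_m$. So $N=\sum_m r_m$ is bounded independently of the $s_i$, as claimed.

\smallskip
\noindent\textit{Step 4. Conclusion.} If $f\in K$ has polar divisor $B$, then $\g(f)\subset H^0(Y,2B)$. Apply Step~3 as $f$ runs over a transcendence basis of $K$. It shows that $C\g\subset\Der(K)$ is a finite dimensional Lie algebra over $C$. By (P), $\g$ kills $K$, a contradiction. \qed

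\section{Actions of additive groups in positive characteristic}\label{sec:p}

Let $\Tr\simeq\bfk^n$ be the group of translations of $\bbA^n_\bfk$.

\begin{pro}\label{pro:p}
Let $\bfk$ be algebraically closed of characteristic $p>0$, and suppose that some $s\in\bfk$ is transcendental over $\F_p$. Let the abstract group $\Tr\rtimes\GL_n(\bfk)$ act faithfully on a quasi-affine variety $X$. Then $X$ has a non-trivial algebraic $\Ga$-action that commutes with a Zariski dense subgroup of $\Tr$.
\end{pro}

The affine group is generated by divisible subgroups, so it preserves each component of the smooth locus of $X$. Choose a component $U$ on which $\Tr$ acts non-trivially. This action is faithful, because all non-trivial translations are conjugate. Set $d=\dim U$ and $K=\bfk(U)$, and fix a normal projective compactification $\Xb$ of $U$, with $H$ and $D$ as in Section~\ref{sec:deg}.

Given a power $q$ of $p$, set $A=\F_q[s]^n\subset\Tr$. Let $A_N$ be the subgroup of vectors whose entries have degree less than $N$; it has $q^{nN}$ elements. Lemma~\ref{lem:digits}, applied to the homothety of ratio $s$, gives a constant $c$ \emph{independent of $q$} such that
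\begin{equation}\label{eq:cN}
\max_{a\in A_N}\deg(a)=O(e^{cN}).
\end{equation}
We fix $q>\exp(2\cdot4^dcd)$.

\subsection{A zero estimate}
Let $\Omega$ be an algebraic closure of $K$, and let $\eta\in U(\Omega)$ be the generic point. For $g\in\GL_n(\bfk)$, choose $\sigma\in\Aut(\Omega/\bfk)$ with $\sigma(g\eta)=\eta$, and set $\tilde g=\sigma\circ g$. This is a homeomorphism of $U(\Omega)$ for the Zariski topology. It fixes $\eta$ and conjugates each $a\in\Tr$ to $g(a)$.

If $g$ is the homothety of ratio $b\in\F_q[s]\setminus\{0\}$, then $\tilde g$ maps $\overline{A\eta}$ onto its subset $\overline{(bA)\eta}$. Decreasing sequences of closed sets are stationary, so
\begin{equation}\label{eq:ideal}
\overline{(bA)\eta}=\overline{A\eta}.
\end{equation}

For a closed set $Z\subset U(\Omega)$, let $\deg Z$ be the sum of the degrees of its irreducible components. We use three consequences of B\'ezout's inequality \cite[Example 12.3.1]{Ful}. First, $\deg(Z\cap Z')\leq\deg Z\deg Z'$. Second, $\deg\tilde gZ\leq c_g\deg Z$ for a constant $c_g$. Third, a set cut out by forms of degree at most $m$ has degree $O(m^d)$. The proof of the next lemma follows the pattern of the zero estimates of Masser and W\"ustholz \cite{MW}.

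\begin{lem}\label{lem:zero}
Let $f\in\sO(U)$ and let $N$ be large. If an $\Omega$-linear combination $w$ of the functions $a^*f$, $a\in A_{N+1}$, vanishes on $A_N\eta$, then it vanishes on $A\eta$.
\end{lem}

\begin{proof}
Let $Z$ be the set of common zeros of the $a^*w$, $a\in A_N$. It contains $\eta$ and is $A_N$-stable. By \eqref{eq:poles} and \eqref{eq:cN}, these functions are sections of $mD$ with $m=O(e^{cN})$. Multiplying them by the $m$-th powers of fixed forms defining $D$, we see that $Z$ is cut out by forms of degree $O(m)$. So $\deg Z=O(e^{cdN})$.

For a closed set $\Gamma$, let $\Sigma(\Gamma)$ be its stabilizer in $\Tr$, and set
\[
\gamma(\Gamma)=\deg\Gamma\cdot[A_N:A_N\cap\Sigma(\Gamma)].
\]
Then $\gamma(Z)=\deg Z$ and $\gamma(\Gamma\cap\Gamma')\leq\gamma(\Gamma)\gamma(\Gamma')$. An irreducible component $\Gamma_0$ of $\Gamma$ satisfies $\gamma(\Gamma_0)\leq\gamma(\Gamma)^2$. For $g$ in the finite set $\Delta=\GL_n(\F_q)\cup\{s\}$, we have $\gamma(\tilde g\Gamma)=O(\gamma(\Gamma))$ uniformly in $N$; for $g=s$ this uses $[A_N:sA_{N-1}]=q^n$.

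Start with a component $\Gamma$ of $Z$ through $\eta$. As long as $\tilde g\Gamma\neq\Gamma$ for some $g\in\Delta$, replace $\Gamma$ by a component of $\Gamma\cap\tilde g\Gamma$ through $\eta$. The dimension drops each time, so there are at most $d$ steps. The final set $\Gamma$ satisfies
\[
\gamma(\Gamma)=O\big((\deg Z)^{2\cdot4^d}\big),
\]
which is less than $q^{nN}$ for large $N$. So $\Sigma(\Gamma)$ contains a non-zero element of $A$. It is also stable under the ring generated by $\Delta$, which is the full matrix ring over $\F_q[s]$. Hence $\Sigma(\Gamma)$ contains $bA$ for some non-zero $b\in\F_q[s]$. By \eqref{eq:ideal}, $A\eta\subset\Gamma\subset Z$.
\end{proof}

\begin{lem}\label{lem:locfin}
Set $K_0=K^A$. For every $f\in\sO(U)$, the functions $a^*f$, $a\in A$, span a finite dimensional space over $K_0$.
\end{lem}

\begin{proof}
Let $r(N,M)$ be the rank of the matrix $((a+b)^*f)_{a\in A_N,\,b\in A_M}$, whose entries lie in $K$; we set $A_\infty=A$. For large $N$, Lemma~\ref{lem:zero} and the symmetry of the matrix give
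\[
r(N+1,\infty)=r(N+1,N)=r(N,N+1)\leq r(N,\infty).
\]
So $r(N,\infty)$ is bounded. Now, elements $f_i\in K$ are linearly independent over $K_0$ if and only if the rows $(b^*f_i)_{b\in A}$ are linearly independent over $K$; this is seen by considering a relation of minimal support. The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:p}}
The group $A$ is abelian of exponent $p$, so it acts unipotently on the spaces of Lemma~\ref{lem:locfin}. Each $f\in\sO(U)$ is thus killed by a power of the augmentation ideal of $\F_p[A]$. Consequently, every non-zero $A$-stable additive subgroup of $\sO(U)$ contains a non-zero invariant.

The functions $f\in\sO(X)$ such that $X_f=\{f\neq0\}$ is affine and contained in $U$ form a non-zero $A$-stable ideal, which injects into $\sO(U)$. Choose a non-zero invariant $f$ in it, and set $R=\sO(X_f)=\sO(U)[1/f]$. The same principle, applied to ideals of denominators, shows that $K_0$ is the fraction field of $R^A$.

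Let $V\subset K_0R$ be a finite dimensional $A$-stable $K_0$-space that contains generators of $R$, with a basis $w_1,\dots,w_r\in R$. Let $S$ be the Zariski closure of $A$ in $\GL(V)$. It is a smooth commutative unipotent group over $K_0$, and it acts faithfully on $\Spec(K_0R)$.

\smallskip
\noindent\textit{First case: $S$ contains a copy of $\Ga$ over $K_0$.} Its action is defined on $R[1/h]$ for some non-zero $h\in R^A$. Replacing $f$ by $f^mh$ with $m$ large, extended by zero to $X$, we get a non-trivial $\Ga$-action on $X_f$ that commutes with $A$.

\smallskip
\noindent\textit{Second case: $S$ contains no such copy.} This remains true over separable extensions of $K_0$ \cite[Proposition B.3.2]{CGP}. By \cite[\S10.2, Theorem 1]{BLR}, every regular function on $S$ is then bounded on $S(K_0)$ with respect to each divisorial valuation of $K_0/\bfk$.

Write $a^*w_j=\sum_im_{ij}(a)w_i$ for $a\in A$. Choose $b_1,\dots,b_r\in A$ such that $\delta=\det(b_l^*w_i)\neq0$. By Cramer's rule, $m_{ij}(a)\in K_0\cap R[1/\delta]$. On a normal projective model of $K_0$, all but finitely many prime divisors are dominated by prime divisors of $\Spec R[1/\delta]$. The $m_{ij}(a)$ have no pole along those, and their poles along the remaining ones have bounded order. So they span a finite dimensional space over $\bfk$.

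It follows that $R$ is generated by a finite dimensional $A$-stable $\bfk$-subspace. The closure of $A$ in the linear group of this subspace is an infinite commutative unipotent group over $\bfk$, so it contains $\Ga$. Again we get a non-trivial $\Ga$-action on $X_f$ that commutes with $A$.

\smallskip
\noindent\textit{Extension to $X$.} The unit $f$ of $\sO(X_f)$ is $\Ga$-invariant. Choose a finitely generated algebra $R'\subset\sO(X)$ containing $f$, such that $X$ is open in $\Spec R'$ and $R'[1/f]=\sO(X_f)$. Replace the time $T$ of the action by $f^mT$. For large $m$, the coaction sends each generator $y$ of $R'$ into $y+fR'[T]$. Since $R'$ is reduced, it injects into $R'[1/f]\times R'/fR'$. So the action extends to $\Spec R'$, and is trivial on $\{f=0\}$. It preserves $X$ and commutes with $A$. \qed

\section{Proofs of Theorems A and B}\label{sec:proofs}

If $\sO(Z)=\bfk$, an automorphism of $\bbA^n\times Z$ acts on $\sO(\bbA^n\times Z)=\sO(\bbA^n)$. If it acts trivially there and $\Aut(Z)=\{\id\}$, it is the identity on the fiber over each $\bfk$-point of $\bbA^n$, hence everywhere. This proves the ``if'' part of Theorem~A.

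From now on, $\bfk$ and $X$ are as in Theorem~A or B, and $\varphi\colon\Aut(\bbA^n_\bfk)\to\Aut(X)$ is an isomorphism. Set $\sfT=\varphi(\Tr)$. Two elementary properties of translations carry over to $\sfT$:
\begin{enumerate}
\item[(T1)] if $A$ is a Zariski dense subgroup of $\Tr$, the centralizer of $\varphi(A)$ is $\sfT$;
\item[(T2)] all non-trivial elements of $\sfT$ are conjugate under $\varphi(\GL_n(\bfk))$.
\end{enumerate}

\subsection{Invariant functions}
As in \cite{AFKKZ} and \cite[\S4]{CRX}, we produce new automorphisms by multiplying the time of a $\Ga$-action by an invariant function. A count of fixed components replaces the cardinality argument of \cite{CRX}.

\begin{lem}\label{lem:inv}
Let $\alpha$ be a $\Ga$-action on $X$ that commutes with $\varphi(A)$, for a Zariski dense subgroup $A\subset\Tr$. Let $f\in\sO(X)$ be invariant under $\alpha$ and $\varphi(A)$. Then $f$ is constant on every irreducible component $X_1$ of $X_{\overline\bfk}$ on which $\alpha$ is non-trivial.
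\end{lem}

\begin{proof}
For $P\in\bfk[T]$, the automorphism $g_P\colon x\mapsto\alpha(P(f(x)),x)$ lies in $\sfT$, by (T1). Suppose that $f$ is not constant on $X_1$. The generic point of $X_1$ has a finite stabilizer in $\Ga$, so $g_P$ is non-trivial on $X_1$ for all but finitely many $P$.

For all but finitely many $c\in\bfk$, the set $X_1\cap\{f=c\}$ contains an irreducible hypersurface of $X_1$ that lies in no other component of $X_{\overline\bfk}$. If $P(c)=0$ and $g_P$ is non-trivial on $X_1$, this hypersurface is an irreducible component of the fixed locus of $g_P$. So the fixed loci of the elements of $\sfT$ have arbitrarily many components. This contradicts (T2).
\end{proof}

\begin{lem}\label{lem:orbit}
Let $\Ga^r$ act on a connected quasi-affine variety over an algebraically closed field. If all invariant regular functions are constant on some irreducible component $X_1$, the action is transitive.
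\end{lem}

\begin{proof}
Suppose that $X_1$ has a non-empty proper closed stable subset $Z$. The ideal of functions that vanish on $Z$ and on all other components is non-zero and stable. It contains a non-zero invariant, which is not constant on $X_1$; this is a contradiction. So $X_1$ is a single orbit, and it meets no other component.
\end{proof}

\subsection{Characteristic zero}
By Proposition~\ref{pro:unip} and \S\ref{par:fields}, the automorphisms $\varphi(e_i(1))$ are unipotent. Their logarithms $\partial_1,\dots,\partial_n$ generate an action of $\sfU=\Ga^n$, and $\sfU(\bfk)$ acts through $\sfT$ by (T1). The image under $\varphi$ of the map which doubles $x_i$ doubles $\partial_i$ and fixes the other $\partial_j$. So the $\partial_i$ are linearly independent, and $\sfU(\bfk)$ injects into $\sfT$.

Set $R=\sO(X)$. By Lemma~\ref{lem:inv}, applied with $A=\Z^n$, the elements of $R^\sfU$ are constant on a component of $X_{\overline\bfk}$. Now $X_{\overline\bfk}$ is irreducible: this follows from normality in Theorem~A, and from Lemma~\ref{lem:orbit} in Theorem~B. Hence $R^\sfU=\bfk$.

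Moreover $R\neq\bfk$. In Theorem~B this is clear. In Theorem~A it is Proposition~\ref{pro:functions}, applied to $V_j=\theta_2(x_1^j)$ and $W_j=\theta_1(x_2^j)$. So $\sfU$ acts non-trivially on $R$. By (T2), $\sfT$ acts faithfully on $R$.

Let $R_1=\{f\in R\,;\,\partial_if\in\bfk\text{ for all }i\}$. After a linear change of the $\partial_i$, this space has a basis $1,t_1,\dots,t_m$ with $m\leq n$ and $\partial_it_j=\delta_{ij}$. Then $R=R'[t_1,\dots,t_m]$, where $R'=\bigcap_{i\leq m}\ker\partial_i$. If $R'\neq\bfk$, a non-zero $\sfU$-invariant of $R'/\bfk$ would give a non-constant element of $R'\cap R_1$, and there is none. So $R=\bfk[t_1,\dots,t_m]$, and $m=n$ because $\sfU(\bfk)$ acts faithfully on $R$.

The morphism $(t_1,\dots,t_n)\colon X\to\bbA^n$ is $\sfU$-equivariant. Therefore $X\simeq\bbA^n\times Z$, where $Z$ is the fiber over $0$, and $\sO(Z)=R^\sfU=\bfk$. The group $\Aut(Z)$ commutes with $\sfU$, so it lies in $\sfT$ by (T1). It acts trivially on $R$, so it is trivial. This proves Theorem~A. If $X$ is quasi-affine, so is $Z$, and then $Z=\Spec\bfk$. This proves Theorem~B in characteristic $0$.

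\subsection{Positive characteristic}
By Proposition~\ref{pro:p} and (T1), there is a non-trivial $\Ga$-action $\alpha$ whose elements lie in $\sfT$. Its conjugates under $\varphi(\GL_n(\bfk))$ commute with each other, and they cover $\sfT$ by (T2). Finitely many of them define an action of $\sfU=\Ga^r$. Choose them so that, on each component of $X$, the dimension of the general orbit is as large as possible. Adding one more conjugate does not change the closures of general orbits, so $\sO(X)^\sfU=\sO(X)^\sfT$. By Lemmas~\ref{lem:inv} and~\ref{lem:orbit}, $\sfU$ is transitive on $X$.

The abelian group $\sfT$ is thus simply transitive. It is identified with the quotient of $\sfU$ by the stabilizer of a point. This quotient is a connected unipotent group of some dimension $m$, so $X\simeq\bbA^m$. The subgroups $\varphi(\bfk^i\times\{0\})$, $0\leq i\leq n$, are closed in $\sfT$, being centralizers in $\sfT$ of images of diagonal matrices. Each has infinite index in the next, so $m\geq n$. The same argument applied to $\varphi^{-1}$ gives $n\geq m$. This completes the proof of Theorem~B. \qed

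\section{Appendix: three examples}\label{sec:examples}

Let $\bfk$ be algebraically closed. Let $C$ be a smooth projective curve of genus at least $3$ with $\Aut(C)=\{\id\}$ (see \cite{Poo}), and fix $c\in C$. Let $M=\bbA^m\times\bbP^r$ with $m\geq 0$, and let $S\subsetneq M$ be a smooth, irreducible, rational closed subvariety. Denote by $M_S$ the blow-up of $M\times C$ along $S\times\{c\}$.

The fibers of $M_S\to C$ are connected unions of rational varieties, so every automorphism preserves each of them. The fiber over $c$ has two components. \emph{If no automorphism exchanges them, then $\Aut(M_S)$ is the stabilizer of $S$ in $\Aut(M)$.} Indeed, an automorphism then acts on the complement of $S\times\{c\}$ in $M\times C$, and on the base $\bbA^m\times C$. It extends to $M\times C$, because $S\times\{c\}$ has codimension at least $2$ and the anticanonical bundle is ample over this base. Finally, a morphism $\bbA^m\times C\to\mathsf{PGL}_{r+1}$ does not depend on the second variable.

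\begin{eg}[The case $n=1$]
Take $M=\bbP^1$ and $S=\{\infty\}$. Contracting one component of the special fiber gives $\bbP^1\times C$. Contracting the other gives a ruled surface with a section of odd self-intersection. So the two are not exchanged, and the smooth projective surface $M_S$ satisfies $\Aut(M_S)\simeq\Aut(\bbA^1)$.
\end{eg}

In the next two examples $n\geq2$. The two components of the special fiber have Picard groups of ranks $1$ and $2$, so they are not exchanged.

\begin{eg}[Characteristic $p$]
The ring $E=\bfk[x_1,\dots,x_n]$ is free over its subring $E^p$ of $p$-th powers, with basis the monomials $x^a$, $0\leq a_i<p$. Let $M=\bbA^n\times\bbP^{p^n-1}$ be the associated projective bundle over $\Spec E^p$. Let $S\simeq\bbA^n$ be the image of the closed embedding
\[
x\mapsto\big((x_1^p,\dots,x_n^p),[x^a]_a\big).
\]
The group $\Aut(\bbA^n)$ acts naturally on $(M,S)$. An automorphism of $M$ that fixes $S$ pointwise is given by a matrix over $E^p$ which multiplies the vector $(x^a)_a$ by a unit of $E$. This unit is a constant, so the matrix is scalar. Hence $X=M_S$ is a smooth variety with $\Aut(X)\simeq\Aut(\bbA^n)$.

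If $X$ were a product $\bbA^n\times Z$, then $Z$ would be smooth with $\sO(Z)=\bfk$, and $X\to\Spec\sO(X)=\Spec E^p$ would be a smooth morphism. But in a chart of the blow-up this morphism has components $x_i^p+zw_i$, where $z$ is a local parameter of $C$ at $c$ and the $w_i$ are coordinates of the chart. Its differential vanishes along $z=w_1=\dots=w_n=0$.
\end{eg}

\begin{eg}[A non-normal variety]
Let $\bfk=\C$. Take $M=\bbA^n\times\bbP^n$, with affine coordinates $(x,v)$, and let $S$ be the divisor at infinity. The automorphisms of $M_S$ are the maps
\[
(x,v)\mapsto(g(x),J(x)v+w(x)),
\]
where $g\in\Aut(\bbA^n)$, $J\in\GL_n(\C[x])$ and $w\in\C[x]^n$.

Choose $c'\neq c$, and let $L$ be the first-order neighborhood of $\{v=0\}$ in $M\times\{c'\}$. Let $X$ be obtained by pinching $M_S$ along the finite morphism $L\to\bbA^n$, $(x,v)\mapsto x+v$ (see \cite{Fer}). Thus $X$ has the same topological space as $M_S$, and $\sO_X$ consists of the functions $f$ such that $\partial f/\partial v_i=\partial f/\partial x_i$ on $L_{\mathrm{red}}$ for all $i$. The normalization of $X$ is $M_S$, and its non-normal locus is $L_{\mathrm{red}}$.

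An automorphism of $M_S$ descends to $X$ if and only if $w=0$ and $J$ is the Jacobian matrix of $g$. Hence $\Aut(X)\simeq\Aut(\bbA^n)$. On the other hand $\sO(M_S)=\C[x]$, so $\sO(X)=\C$. In particular $X$ is not a product $\bbA^n\times Z$.
\end{eg}

\end{document}
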